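\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbf F}
\newcommand{\f}{\mathbf f}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\h}{\mathbf h}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\be}{\boldsymbol\beta}
\newcommand{\ga}{\boldsymbol\gamma}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\Sing}{\mathfrak S_{\F}^{\ast}}
\newcommand{\Int}{\mathfrak I_{\F}}
\DeclareMathOperator{\rank}{rank}
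\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{On the error term for forms in prime variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_1,\ldots,F_R$ be a non-singular system of integral forms of degree $d\ge2$ in $n\ge 2^{d+15}d^3R^2$ variables. We show that the asymptotic formula for its zeros of size $P$ in prime variables holds with relative error $O(P^{\Theta-1}\log^2P)$, where $\Theta$ is the supremum of the real parts of the zeros of Dirichlet $L$-functions. Up to logarithms, the saving is $P^{-1/8}$ by the recent proof of the quasi-Riemann hypothesis. It is $P^{-1/2}$ on the generalised Riemann hypothesis, and this is then best possible. With more variables we obtain an expansion with any prescribed power saving. The main tool is a Weyl inequality over primes with an arbitrarily large exponent, in $d^{O(1)}2^dR^2$ variables.
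\end{abstract}

\maketitle

\section{Introduction}

Birch \cite{Birch} counted the integral zeros of a system of forms in many variables, and his asymptotic formula saves a power of the size of the box. The formulae known for zeros with prime coordinates save only powers of a logarithm. The aim of this paper is to find the true size of the error in the prime case.

Let $\F=(F_1,\ldots,F_R)$ be forms of degree $d\ge2$ in $\Z[x_1,\ldots,x_n]$, and let $V\subseteq\mathbb A^n$ be their zero locus. Throughout, $\F$ is assumed to be a \emph{non-singular system}: its Jacobian matrix has rank $R$ at each non-zero complex point of $V$. Fix a box $\mathfrak B=I_1\times\cdots\times I_n$, where $I_j=(b_j',b_j'']$ and $0<b_j'<b_j''<1$, and put
\[
N_\F(P)=\sum_{\substack{\x\in P\mathfrak B\\ \F(\x)=\mathbf 0}}\Lambda(x_1)\cdots\Lambda(x_n).
\]
We define the normalised error $\mathcal R(P)$ by
\[
N_\F(P)=P^{n-Rd}\big(\Sing\Int+\mathcal R(P)\big).
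\]
Here $\Sing$ and $\Int$ are the usual singular series and singular integral, recalled in \eqref{singular}. Their product is positive when $V$ has non-singular points in the $p$-adic units for every $p$, and a real point in the interior of $\mathfrak B$.

Cook and Magyar \cite{CM} obtained the first asymptotic formula of this generality, for $n$ of tower type in $d$. For one form, Yamagishi \cite{Y1,Y2} reduced the number of variables to $d^{O(1)}4^d$. Liu and Zhao \cite{LZ} proved that
\begin{equation}\label{LZ}
\mathcal R(P)\ll_A(\log P)^{-A}\qquad\text{when}\quad n\ge4^{d+2}d^2R^5,
\end{equation}
and deduced that the prime points are Zariski dense in $V$ under the local conditions. Their work was extended to differing degrees by Liu and Xie \cite{LX,LX2}. For $R=1$ and $d\ge4$, Diao and Yamagishi \cite{DY} recently proved a smoothed form of \eqref{LZ} for $n\ge24d^42^d$, with the same logarithmic saving.

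Let $\Theta$ be the supremum of the real parts of the zeros of all Dirichlet $L$-functions. The generalised Riemann hypothesis (GRH) asserts that $\Theta=\frac12$. The preprint \cite{OA} proves that no Dirichlet $L$-function vanishes for $\Re s>\frac78$ (see also \cite{BL}), so that
\begin{equation}\label{QRH}
\Theta\le\tfrac78 .
\end{equation}
Our main result says that $\mathcal R(P)$ obeys the same bound as the relative error in the prime number theorem for progressions.

\begin{theorem}\label{thm1}
Suppose that $n\ge2^{d+15}d^3R^2$. Then
\[
N_\F(P)=\Sing\Int P^{n-Rd}+O\big(P^{n-Rd-1+\Theta}(\log P)^2\big).
\]
In particular $\mathcal R(P)\ll P^{-1/8}(\log P)^2$, and on GRH $\mathcal R(P)\ll P^{-1/2}(\log P)^2$.
\end{theorem}

The exponent cannot be improved without a wider zero-free region for the zeta function, and on GRH it cannot be improved at all.

\begin{theorem}\label{thm2}
Suppose that $n\ge2^{d+15}d^3R^2$ and $\Sing\Int>0$.

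\textup{(i)} Let $\max(\frac12,2\Theta-1)\le\theta<1$; by \eqref{QRH} this allows every $\theta\in[\frac34,1)$. Then $\mathcal R(P)\ll P^{\theta-1+\varepsilon}$ holds for all boxes and all $\varepsilon>0$ if and only if $\zeta(s)\ne0$ for $\Re s>\theta$.

\textup{(ii)} If $\Theta<\frac34$, and in particular on GRH, then $\mathcal R(P)$ is not $o(P^{-1/2})$.
\end{theorem}

Both theorems come from an expansion that can be carried to any order. For $J\subseteq\{1,\ldots,n\}$ we define in \eqref{defEJ} a term $E_J(P)$. It is formed like the product $\Sing\Int$, except that in each coordinate $j\in J$ the expected distribution of the primes is replaced by the error in the prime number theorem for progressions.

\begin{theorem}\label{thm3}
Let $k\ge0$ be an integer, and suppose that $n\ge2^{d+13}(k+1)^2d^3R^2$. Then
\[
N_\F(P)=P^{n-Rd}\sum_{|J|\le k}E_J(P)+O\big(P^{n-Rd-(k+1)(1-\Theta)+\varepsilon}\big).
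\]
Here $E_\emptyset(P)=\Sing\Int$ and $E_J(P)\ll(P^{\Theta-1}\log^2P)^{|J|}$. If $k\ge1$, then
\begin{equation}\label{first}
\sum_{|J|=1}E_J(P)=\Sing\Big(\frac1P\sum_x\Lambda(x)\,\mathfrak W\Big(\frac xP\Big)-\int_0^1\mathfrak W(\xi)\,d\xi\Big)+O(P^{-1}),
\end{equation}
where $\mathfrak W$ is the piecewise $C^1$ function given in \eqref{defW}.
\end{theorem}

By \eqref{QRH}, the relative error in Theorem \ref{thm3} is $O(P^{-(k+1)/8+\varepsilon})$. For sums of several primes, a secondary term governed by the zeros of $\zeta$ was studied by Friedlander and Goldston \cite{FG}.

Some small power saving can be had by inserting \eqref{QRH} into the arguments of \cite{LZ} or \cite{DY}. In those papers, however, the saving on the minor arcs comes from a single monomial, and its exponent tends to zero with $1/d$. Theorem \ref{thm1} requires the savings from many prime variables to multiply, although the variables are coupled by $\F$. This is the content of the next result. Put
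\[
S(\al)=\sum_{\x\in P\mathfrak B}\Lambda(x_1)\cdots\Lambda(x_n)e\big(\al\cdot\F(\x)\big),\qquad
\hgt(\al)=\min_{q\in\N}\max\big(q,P^d\|q\al\|\big).
\]

\begin{theorem}\label{thm4}
Let $B\in\N$, and suppose that $n\ge2^{d+9}B^2d^3R^2$. Then for all $\al\in\R^R$,
\[
S(\al)\ll P^n(\log P)^{O(1)}\min\big(\hgt(\al),P^{1/2}\big)^{-B}.
\]
\end{theorem}

The closest earlier estimates are those of Yamagishi \cite{Y1} for one form. He factors the prime variables as $x_j=y_jz_j$ and applies Weyl differencing to both $\y$ and $\z$, at a cost of $4^d$. We start from the same factorisation but difference in $\z$ alone. The vectors $\y$ for which the sum over $\z$ is large may form a very sparse set. Its projection to a suitable block of coordinates is much denser, and contains $2d$ collinear points. Interpolation at these points replaces differencing in $\y$.

The hypothesis of Theorem \ref{thm1} is weaker than that of \eqref{LZ} when $d\ge15$ or $R\ge11$. For small $d$ and $R$ we do not reach the sharp exponent in the whole range of \eqref{LZ}. We do obtain a power saving in a range which contains both that range and the range of \cite{DY}.

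\begin{theorem}\label{thm5}
Suppose that $n\ge40d2^dR(R+1)$. Then $\mathcal R(P)\ll P^{-\eta}$ for some $\eta=\eta_{d,R}>0$. The same holds when $\Lambda$ is restricted to the primes.
\end{theorem}

Sections 2--4 contain notation, classical lemmas and the geometry that we need. In Section 5 we treat several large exponential sums at once. This is applied to mean values in Section 6 and to sums over primes in Section 7. The minor and major arcs are handled in Sections 8 and 9, and the proofs are completed in Section 10. The bound \eqref{QRH} is used only in Section 10.

\section{Notations}

We put $e(z)=e^{2\pi iz}$ and $L=\log P$, and take $P$ to be large. For a real vector, $|\cdot|$ is the maximum norm and $\|\cdot\|$ is the distance in this norm to the nearest integer vector. Implied constants may depend on $\F$, $\mathfrak B$, $\varepsilon$ and fixed integers such as $k$. We write $X\lesssim Y$ for $X\ll YL^{O(1)}$. The symbol $\E$ denotes an average over a finite set, and $\y\circ\z=(y_1z_1,\ldots,y_nz_n)$.

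A \emph{real form} is a homogeneous polynomial of degree $d$ in $\R[x_1,\ldots,x_n]$, possibly zero. For $W\subseteq\{1,\ldots,n\}$ we obtain $G_W$ from a real form $G$ by setting $x_j=0$ for $j\notin W$, and we put
\[
G^W=G-G_W-G_{W^c}.
\]
Thus $G^W$ consists of the monomials that involve both $W$ and its complement. For $Z\ge1$ let
\[
M(G;Z)=\sup_{\mathcal B,\,g}\ \lfloor Z\rfloor^{-n}\Big|\sum_{\x\in\mathcal B}e\big(G(\x)+g(\x)\big)\Big|.
\]
Here $\mathcal B$ runs over boxes in $\Z^n$ with at most $Z$ integers on each side, and $g$ runs over real polynomials of degree less than $d$. If $G$ involves only some of the variables, then $M(G;Z)$ also bounds the corresponding normalised sums over those variables.

Let $\widetilde G$ be the symmetric $d$-linear form with $\widetilde G(\x,\ldots,\x)=d!\,G(\x)$. For a tuple $\h=(\h_1,\ldots,\h_{d-1})$ of vectors in $\Z^n$, put
\[
\Phi(G;\h)=\big(\widetilde G(\h_1,\ldots,\h_{d-1},\mathbf e_j)\big)_{1\le j\le n}.
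\]
For a system $\f$ of $R$ integral forms of degree $d$, $\Phi(\f;\h)$ is the integer matrix with rows $\Phi(f_i;\h)$. We write $V_\f^\ast\subseteq\mathbb A^n$ for the locus where the Jacobian matrix of $\f$ has rank less than $R$.

The major arcs are $\mathfrak M(Q)=\{\al\in(\R/\Z)^R:\hgt(\al)\le Q\}$, and the minor arcs $\mathfrak m(Q)$ are their complement. For every $Q\ge1$ the measure of $\mathfrak M(Q)$ satisfies
\begin{equation}\label{measure}
|\mathfrak M(Q)|\ll Q^{R+1}P^{-Rd}.
\end{equation}

\section{Classical lemmas}

The first lemma combines Weyl differencing with Davenport's shrinking lemma. It is contained in \cite[Section 2]{Birch}; see also \cite[Lemmas 3.1, 3.2 and 3.5]{LZ}. To cover an arbitrary real form, one applies these results to the system of all monomials of degree $d$.

\begin{lemma}\label{weyl}
Let $G$ be a real form and $1\le X\le Z$. The number of $\h$ with $|\h|\le X$ and $\|\Phi(G;\h)\|\le X^{d-1}Z^{-d}$ is
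\[
\gg_{n,d}X^{(d-1)n}M(G;Z)^{2^{d-1}}(\log2Z)^{-n}.
\]
\end{lemma}

\begin{lemma}\label{count}
Let $\f$ be a system of $R$ integral forms with $\codim V_\f^\ast\ge\kappa$. Uniformly for $\y\in\N^n$ and $X\ge1$, there are $O_\f(X^{(d-1)n-\kappa})$ tuples $\h$ with $|\h|\le2X$ and $\rank\Phi(\f(\y\circ\x);\h)<R$.
\end{lemma}

\begin{proof}
By \cite[Lemma 3.3]{Birch}, the variety $\rank\Phi(\f;\h)<R$ has dimension at most $(d-1)n-\kappa$. The rank condition in the lemma says that $(\y\circ\h_1,\ldots,\y\circ\h_{d-1})$ lies on this variety. A fixed variety of dimension $m$ has $O(X^m)$ points in any Cartesian product of sets with $O(X)$ elements each.
\end{proof}

\begin{lemma}\label{cramer}
Let $A$ be an integer $R\times n$ matrix of rank $R$ with entries $O(K)$, and suppose that $\|\ga A\|\le\eta$. Then there is $q\in\N$ with $q\ll K^R$ and $\|q\ga\|\ll K^{R-1}\eta$.
\end{lemma}

\begin{proof}
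Take an invertible $R\times R$ submatrix, let $q$ be the absolute value of its determinant, and multiply by its adjugate.
\end{proof}

\begin{lemma}\label{subdivide}
Let $G$ be a real form in the variables $x_j$ $(j\in W)$, let $\deg g<d$, and let $\mathcal B\subseteq\Z^W$ be a box whose $j$-th side contains at most $Z_j$ integers. Suppose that
\[
\Big|\sum_{\x\in\mathcal B}e\big(G(\x)+g(\x)\big)\Big|\ge\delta\prod_{j\in W}Z_j.
\]
If $Z\ge1$, $u_j\in\N$ and $u_jZ\ll Z_j$ for $j\in W$, then $M(G(\bu\circ\x);Z)\gg\delta$.
\end{lemma}

\begin{proof}
Split the $j$-th side into $O(Z_j/Z)$ progressions of difference $u_j$ and length at most $Z$. On a product of such progressions the phase becomes $G(\bu\circ\x)$ plus terms of lower degree.
\end{proof}

\begin{lemma}\label{cut}
Let $|\lambda_j|\le1$, and suppose that
\[
\big|\E_{1\le x_1,\ldots,x_n\le P}\,\lambda_1(x_1)\cdots\lambda_n(x_n)e(G(\x))\big|\ge\delta.
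\]
Then $M(G^W;P)\ge\delta^4$ for every $W$.
\end{lemma}

\begin{proof}
Write $\x=(\bu,\bv)$ according to $W$ and $W^c$. Two applications of Cauchy's inequality give
\[
\delta^4\le\E_{\bu,\bv,\bu',\bv'}\,e\big(G(\bu,\bv)-G(\bu,\bv')-G(\bu',\bv)+G(\bu',\bv')\big).
\]
For fixed $\bu'$ and $\bv'$, the part of the phase of degree $d$ in $(\bu,\bv)$ is $G^W$.
\end{proof}

\section{Geometric considerations}

The following argument is taken from the proof of \cite[Lemma 8.2]{LZ}.

\begin{lemma}\label{geom}
For every $W\subseteq\{1,\ldots,n\}$ we have
\[
\codim V^\ast_{\F-\F_{W^c}}\ge|W|-2R\qquad\text{and}\qquad\codim V^\ast_{\F_W}\ge2|W|-n-2R.
\]
\end{lemma}

\begin{proof}
The cone $V_\F^\ast$ meets $V$ only at the origin, so $\dim V_\F^\ast\le R$. For $\be\in\mathbb P^{R-1}$, consider the cone defined by $\be\cdot\partial_j\F=0$ for $j\in W$. A further $n-|W|$ homogeneous equations cut it down to a subset of $V_\F^\ast$, so its dimension is at most $n-|W|+R$. The union $Y$ of these cones is the projection of an incidence variety in $\mathbb A^n\times\mathbb P^{R-1}$. Hence $\dim Y\le n-|W|+2R$.

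For $j\in W$, the systems $\F$ and $\F-\F_{W^c}$ have the same $j$-th partial derivatives. Thus $V^\ast_{\F-\F_{W^c}}\subseteq Y$, which gives the first bound. The singular locus of $\F_W$ inside $\mathbb A^W$ is $Y\cap\mathbb A^W$, which gives the second.
\end{proof}

\section{A simultaneous form of Weyl's inequality}

We show that several large exponential sums give rise to one and the same tuple $\h$. The proof adapts to the integers the positive correlation of multilinear varieties over finite fields; see Lovett \cite{Lovett}.

\begin{proposition}\label{simul}
Let $\f$ be a system of $R$ integral forms with $\codim V_\f^\ast\ge\kappa>0$. Let $G_1,\ldots,G_s$ be real forms, let $Z\ge1$, and let $\y\in\N^n$. Suppose that $X\ge1$ and
\begin{equation}\label{condX}
X^\kappa\ge C_0(\log2Z)^{ns}\prod_{i=1}^sM(G_i;Z)^{-2^{d-1}},
\end{equation}
where $C_0$ is large in terms of $\f$ and $s$.

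\textup{(i)} If $X\le Z$, then there is a tuple $\h$ with $|\h|\le2X$ such that
\[
\rank\Phi(\f(\y\circ\x);\h)=R\quad\text{and}\quad\|\Phi(G_i;\h)\|\le(2X)^{d-1}Z^{-d}\quad(1\le i\le s).
\]

\textup{(ii)} If $\pm G_1\pm\cdots\pm G_s=\ga\cdot\f(\y\circ\x)$ for some choice of signs and some $\ga\in\R^R$, then there is $q\in\N$ with
\[
\max\big(q,Z^d\|q\ga\|\big)\ll\big(X^{d-1}|\y|^d\big)^R.
\]
\end{proposition}

\begin{proof}
Suppose that $X\le Z$, and put $\eta=X^{d-1}Z^{-d}$. For $0\le l\le d-1$, let $N_l$ count the families of tuples $\h^{(1)},\ldots,\h^{(s)}$ such that
\begin{itemize}
\item the first $l$ vectors of $\h^{(i)}$ do not depend on $i$ and have norm at most $2X$;
\item the other vectors have norm at most $X$;
\item $\|\Phi(G_i;\h^{(i)})\|\le2^l\eta$ for every $i$.
\end{itemize}
By Lemma \ref{weyl} and \eqref{condX} we have $N_0\gg C_0X^{s(d-1)n-\kappa}$.

Let $l<d-1$, and fix all the vectors except those in position $l+1$. Let $\mathcal A\subseteq(\Z^n)^s$ be the set of choices $(\ba_1,\ldots,\ba_s)$ for that position which are counted by $N_l$. The differences $\ba_i-\ba_1$ split $\mathcal A$ into $O(X^{(s-1)n})$ classes. Subtract one member of a largest class from all of its members. This produces $\gg X^{-(s-1)n}|\mathcal A|$ distinct points $(\ba,\ldots,\ba)$ with $|\ba|\le2X$. By linearity they satisfy the inequalities with $2^{l+1}\eta$. Summing over the fixed vectors, we obtain $N_{l+1}\gg X^{-(s-1)n}N_l$. Therefore
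\[
N_{d-1}\gg C_0X^{(d-1)n-\kappa},
\]
and (i) follows from Lemma \ref{count}.

When $X\le Z$, part (ii) follows from (i) and Lemma \ref{cramer} with $K=X^{d-1}|\y|^d$. When $X>Z$, Dirichlet's theorem supplies $q\ll X^{(d-1)R}$ with $\|q\ga\|\le X^{1-d}$, and then $Z^d\|q\ga\|\le X$.
\end{proof}

\section{A mean value theorem}

Liu and Zhao \cite[Sections 4--5]{LZ} showed that arbitrary weights can be handled on average, because different frequencies are nearly orthogonal on a block of variables. We put their idea in the form of a Hal\'asz--Montgomery large values estimate, using several blocks. The only property of $\Lambda$ used in this section is that $|\Lambda(x)|\le L$ for $x\le P$.

\begin{proposition}\label{large}
Let $\ell\ge1$ and $w>2R$ be integers with $n\ge\ell w$, and put
\[
\nu=\frac2\ell+\frac{5(d-1)2^dR(R+1)}{w-2R}.
\]
For $0<\delta\le1$, the set $\mathcal A(\delta)$ of $\al\in(\R/\Z)^R$ with $|S(\al)|\ge\delta(PL)^n$ satisfies
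\[
|\mathcal A(\delta)|\lesssim\delta^{-\nu}P^{-Rd}.
\]
\end{proposition}

\begin{proof}
Put $\lambda_j=L^{-1}\Lambda1_{PI_j}$ and $\lambda_U(\x)=\prod_{j\in U}\lambda_j(x_j)$. In this proof all variables are averaged over $[1,P]$. Partition the indices into sets $W_1,\ldots,W_\ell$, each of size at least $w$.

Call $\al,\al'\in\mathcal A(\delta)$ \emph{adjacent} if $M((\al-\al')\cdot\F_W;P)\ge\delta^2/2$ for one of the blocks $W=W_i$. We have
\[
(\al-\al')\cdot\F_W+(\al\cdot\F)^W-(\al'\cdot\F)^W=(\al-\al')\cdot(\F-\F_{W^c}).
\]
For an adjacent pair, Lemma \ref{cut} shows that the product of the values of $M(\,\cdot\,;P)$ at the three forms on the left is at least $\delta^{10}/2$. Lemma \ref{geom} and Proposition \ref{simul}(ii), with $\y=(1,\ldots,1)$, then give
\begin{equation}\label{adjacent}
\hgt(\al-\al')\lesssim\delta^{-5(d-1)2^dR/(w-2R)}.
\end{equation}
We claim that a set of pairwise non-adjacent points of $\mathcal A(\delta)$ has at most $2\ell\delta^{-2/\ell}$ elements. On taking a maximal such set, the proposition follows from \eqref{adjacent} and \eqref{measure}.

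For $0\le i\le\ell$ put $U_i=W_{i+1}\cup\cdots\cup W_\ell$ and
\[
\mu_i(\al)=\max_{\deg g<d}\big|\E_{\x_{U_i}}\lambda_{U_i}(\x)\,e\big(\al\cdot\F_{U_i}(\x)+g(\x_{U_i})\big)\big|.
\]
For $\al\in\mathcal A(\delta)$ we have $\delta\le\mu_0(\al)\le\cdots\le\mu_\ell(\al)=1$. Hence $\mu_{i-1}(\al)\ge\delta^{1/\ell}\mu_i(\al)$ for some $i$. Suppose that $\al_1,\ldots,\al_m$ are pairwise non-adjacent and satisfy this with the same $i$. Choose $g_r$ attaining the maximum in $\mu_{i-1}(\al_r)$, with its constant term chosen to make the average positive. Put
\[
\Xi_r(\x_{W_i})=\mu_{i-1}(\al_r)^{-1}\,\E_{\x_{U_i}}\lambda_{U_i}(\x)\,e\big(\al_r\cdot\F_{U_{i-1}}(\x)+g_r(\x_{U_{i-1}})\big).
\]
Then $\E\,\lambda_{W_i}\Xi_r=1$ and $|\Xi_r|\le\mu_i(\al_r)/\mu_{i-1}(\al_r)\le\delta^{-1/\ell}$. If $r\ne r'$, then averaging first over $\x_{W_i}$ gives
\[
|\E\,\Xi_r\overline{\Xi_{r'}}|\le\delta^{-2}M\big((\al_r-\al_{r'})\cdot\F_{W_i};P\big)\le\tfrac12 .
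\]
By Cauchy's inequality,
\[
m^2\le\E\,|\Xi_1+\cdots+\Xi_m|^2\le m\delta^{-2/\ell}+\tfrac12m^2.
\]
Thus $m\le2\delta^{-2/\ell}$, which proves the claim.
\end{proof}

\section{Exponential sums over primes}

We begin with an interpolation lemma. The integer $m$ in it is a generalised factorial in the sense of Bhargava \cite{Bh}.

\begin{lemma}\label{interp}
Let $\mathcal T$ be a set of $2d$ integers in $[0,H)$. There is a positive integer $m\le H^{2d}$, depending only on $\mathcal T$, with the following property. Suppose that $p\in\R[t]$ has degree at most $d$, and that
\[
\|p(t)\|\le\eta<(d+2)^{-1}H^{-2d^2}\qquad(t\in\mathcal T).
\]
Then the coefficient $\lambda$ of $t^d$ in $p$ satisfies $\|m\lambda\|\le(d+1)m\eta$.
\end{lemma}

\begin{proof}
Consider the polynomials of degree at most $d$ that take integer values on $\mathcal T$. By Lagrange interpolation, their coefficients of $t^d$ form a group $m^{-1}\Z$ with $m\in\N$. Let $p_1$ be such a polynomial with leading coefficient $1/m$. The values on $\mathcal T$ of
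\[
1,\ t,\ \ldots,\ t^{d-1},\ p_1,\ tp_1,\ \ldots,\ t^{d-1}p_1
\]
form an integer matrix. Its determinant is $m^{-d}$ times the Vandermonde determinant of $\mathcal T$. Hence $m^d\le H^{d(2d-1)}$.

Let $a_t$ be the integer nearest to $p(t)$. The divided difference of $(a_t)$ on any $d+2$ points of $\mathcal T$ is at most $(d+2)\eta$ in absolute value, since that of $p$ is zero. It is rational, with denominator at most $H^{(d+1)(d+2)/2}\le H^{2d^2}$, and so it vanishes. Therefore $a_t=p_0(t)$ on $\mathcal T$ for a polynomial $p_0$ of degree at most $d$. The coefficient of $t^d$ in $p_0$ lies in $m^{-1}\Z$. Taking a divided difference on $d+1$ points shows that it differs from $\lambda$ by at most $(d+1)\eta$.
\end{proof}

\begin{proposition}\label{point}
Let $\ell\ge1$ and $w>2R$ be integers with $n\ge(\ell+1)w$, and put
\[
\omega=\frac{3d(2R+3)}\ell+\frac{(6d+4)(d-1)2^dR}{w-2R}.
\]
Then $S(\al)\lesssim P^n\min(\hgt(\al),P^{1/2})^{-1/\omega}$.
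\end{proposition}

\begin{proof}
Put $G=\al\cdot\F$ and $\kappa=w-2R$. Write $|S(\al)|=\delta(PL)^n$, where we may suppose that $0<\delta\le1$. Let $C$ be a large constant, let $H$ be the least power of two exceeding $\delta^{-3/\ell}L^C$, and put
\[
X=\delta^{-(6d+4)2^{d-1}/\kappa}L^C,\qquad Q_1=LH^{d(R+1)}X^{(d-1)R}.
\]
Then $Q_1^2H^d\lesssim\delta^{-\omega}$. If $Q_1>P^{1/4}$ the proposition follows. We therefore assume that
\begin{equation}\label{small}
XH^{2d}\le Q_1\le P^{1/4},
\end{equation}
and prove that $\hgt(\al)\ll Q_1^2H^d$. The implied constants in Steps 1--3 do not depend on $C$.

\medskip\noindent\emph{Step 1: factorisation.}
Take $U=P^{1/3}$. Vaughan's identity gives, on the integers greater than $U$,
\[
\Lambda=\mu_{\le U}*\log-(\mu_{\le U}*\Lambda_{\le U})*1+(\mu_{>U}*1)*\Lambda_{>U}.
\]
Hence $\Lambda1_{PI_j}$ is a sum of $O(L^2)$ functions
\begin{equation}\label{piece}
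x\longmapsto1_{PI_j}(x)\sum_{\substack{yz=x\\ Y_j\le y<2Y_j,\ Z_j\le z<2Z_j}}a_j(y)c_j(z).
\end{equation}
Here $Y_j\le Z_j$ are powers of two with $Y_jZ_j\asymp P$, and $a_j,c_j\ll L\tau$, where $\tau$ is the divisor function. If $Y_j<H$, then $Y_j<P^{1/4}$, and we may take $c_j$ to be $1$ or $\log$. In this case we say that $j$ is of type I. If $Y_j\ge H$, we say that $j$ is of type II.

We can choose one function \eqref{piece} for each $j$ so that the corresponding part of $S(\al)$ is $\gtrsim\delta P^n$ in absolute value. Each of these functions has $\ell^1$ norm $\lesssim P$. So for any set $I$ of indices, we can fix the $x_j$ with $j\notin I$ in such a way that the remaining sum is $\gtrsim\delta P^{|I|}$ in absolute value.

Fix a power of two $Z\asymp P^{1/2}$ with $Z\le\min_jZ_j$. Call a power of two $D\ge1$ \emph{admissible} if $DZH\le\min_jY_jZ_j$. By \eqref{small}, $D=1$ is admissible. We shall show that for each admissible $D$ there is $q_D\in\N$ with
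\begin{equation}\label{goal}
q_D\le Q_1\qquad\text{and}\qquad\|q_DD^d\al\|\le Q_1Z^{-d}.
\end{equation}

\medskip\noindent\emph{Step 2: at least $w$ indices are of type I.}
Let $W$ be a set of $w$ such indices. Fix the variables outside $W$ as above, and then fix the $y_j$ with $j\in W$ by the pigeonhole principle. We have $y_j\le H$. Put $y_j=1$ for $j\notin W$. After removing any logarithms by partial summation, we may apply Lemma \ref{subdivide} with $u_j=D$, since $DZ\le Z_j$. This gives
\[
M\big(D^dG_W(\y\circ\x);Z\big)\gtrsim\delta .
\]
Since $Dy_jZ\ll P$ for all $j$, Lemmas \ref{cut} and \ref{subdivide} also give
\[
M\big(D^dG^W(\y\circ\x);Z\big)\gg\delta^4 .
\]
The sum of these two forms is $D^d\al\cdot\f(\y\circ\x)$, where $\f=\F-\F_{W^c}$. By Lemma \ref{geom}, $\codim V_\f^\ast\ge\kappa$, and \eqref{condX} holds if $C$ is large. Now \eqref{goal} follows from Proposition \ref{simul}(ii).

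\medskip\noindent\emph{Step 3: fewer than $w$ indices are of type I.}
There is then a set $I$ of $\ell w$ indices of type II. Fix the variables outside $I$ as above, and let $G^\ast(\x_I)$ be the resulting phase. Cauchy's inequality in $\z$ gives
\[
\E_{\y,\y'}\,\sigma(\y,\y')\prod_{j\in I}|a_j(y_j)a_j(y_j')|\gtrsim\delta^2,
\]
where $\y$ and $\y'$ run over $\prod_{j\in I}[Y_j,2Y_j)$ and
\[
\sigma(\y,\y')=\Big(\prod_{j\in I}Z_j\Big)^{-1}\Big|\sum_{\z\in\mathcal B(\y,\y')}e\big(G^\ast(\y\circ\z)-G^\ast(\y'\circ\z)\big)\Big|
\]
for certain boxes $\mathcal B(\y,\y')\subseteq\prod_{j\in I}[Z_j,2Z_j)$. We have $\sigma\le1$, and the third moment of $a_j$ is $\lesssim1$. Hence H\"older's inequality yields $\E\,\sigma\ge\E\,\sigma^{3/2}\gtrsim\delta^3$. We can therefore fix $\y'$ and find a set $\mathcal Y$ of density $\gtrsim\delta^3$ such that $\sigma(\y,\y')\gtrsim\delta^3$ for all $\y\in\mathcal Y$.

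Split $I$ into $\ell$ blocks of size $w$. The set $\mathcal Y$ lies in the product of its projections to these blocks. So for one block $W$, the projection $\mathcal Y_W$ has density $\gtrsim\delta^{3/\ell}$.

Let $D$ be admissible. For $j\in W$, both $Z_j/Z$ and $Y_j/H$ are powers of two that are at least $1$, and their product is at least $D$. We can thus write
\[
D=u_jv_j,\qquad u_j,v_j\in\N,\quad u_j\le Z_j/Z,\quad v_j\le Y_j/H .
\]
For $\y\in\mathcal Y$, fix the $z_j$ with $j\in I\setminus W$ by the pigeonhole principle, and apply Lemma \ref{subdivide}. We obtain
\begin{equation}\label{proj}
M\big(G_W(\y\circ\bu\circ\x)-G_W(\y'\circ\bu\circ\x);Z\big)\gtrsim\delta^3 .
\end{equation}
The coordinates of $\y$ outside $W$ affect only terms of lower degree, and do not appear in \eqref{proj}. Hence \eqref{proj} holds for every $\y\in\mathcal Y_W$.

Each point of $\mathcal Y_W$ has $H$ representations as $\y_0+t\bv$ with $0\le t<H$ and $\y_0\in\prod_{j\in W}[0,2Y_j)$. By the choice of $H$, if $C$ is large there are a vector $\y_0$ and a set $\mathcal T$ of $2d$ integers in $[0,H)$ such that $\y_0+t\bv\in\mathcal Y_W$ for all $t\in\mathcal T$. Put
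\[
G_t(\x)=G_W\big((\y_0+t\bv)\circ\bu\circ\x\big)-G_W(\y'\circ\bu\circ\x).
\]
This is a polynomial in $t$ of degree at most $d$, and the coefficient of $t^d$ is $D^dG_W(\x)$.

By Lemmas \ref{cut} and \ref{subdivide}, $M(D^dG^W;Z)\gg\delta^4$. We apply Proposition \ref{simul}(i) to the $2d+1$ forms $G_t$ $(t\in\mathcal T)$ and $D^dG^W$, with $\f=\F-\F_{W^c}$ and with the vector $(1,\ldots,1)$. The product of the values of $M$ is $\gtrsim\delta^{6d+4}$, so \eqref{condX} holds, and $X\le Z$ by \eqref{small}. We obtain $\h$ with $|\h|\le2X$ and $\rank\Phi(\f;\h)=R$ such that
\[
\|\Phi(G_t;\h)\|\le\eta\quad(t\in\mathcal T),\qquad\|D^d\Phi(G^W;\h)\|\le\eta,
\]
where $\eta=(2X)^{d-1}Z^{-d}$. By \eqref{small} we have $\eta H^{2d^2}\ll P^{-d/4}$. Lemma \ref{interp}, applied to each coordinate of $\Phi(G_t;\h)$, therefore gives $\|mD^d\Phi(G_W;\h)\|\ll m\eta$ for some $m\le H^{2d}$. Since $G_W+G^W=\al\cdot\f$, it follows that
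\[
\|mD^d\al\,\Phi(\f;\h)\|\ll m\eta .
\]
By Lemma \ref{cramer} there is $q\ll X^{(d-1)R}$ with $\|qmD^d\al\|\ll mX^{(d-1)R}Z^{-d}$. This proves \eqref{goal} with $q_D=qm$.

\medskip\noindent\emph{Step 4: conclusion.}
Let $q=q_1$, and choose $\be\equiv q\al$ modulo $\Z^R$ with $|\be|=\|q\al\|$. We claim that
\begin{equation}\label{boot}
|\be|\le Q_1^2(DZ)^{-d}
\end{equation}
for every admissible $D$. For $D=1$ this follows from \eqref{goal}. If it holds for $D/2$, then $|q_DD^d\be|\le2^dQ_1^3Z^{-d}<\frac12$ by \eqref{small}. Hence
\[
D^d|\be|\le|q_DD^d\be|=\|qq_DD^d\al\|\le Q_1^2Z^{-d},
\]
which is \eqref{boot}. The largest admissible $D$ has $DZ\gg P/H$. Therefore $\hgt(\al)\ll Q_1^2H^d$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Take $\ell=30BdR$ and $w=12Bd^22^dR$ in Proposition \ref{point}. Each of the two terms in $\omega$ is at most $1/(2B)$, and $(\ell+1)w\le2^{d+9}B^2d^3R^2$.
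\end{proof}

\section{The minor arcs estimate}

\begin{lemma}\label{minor}
Let $1\le Q\le P^{1/4}$.

\textup{(i)} If $n\ge2^{d+13}(k+1)^2d^3R^2$, then
\[
\int_{\mathfrak m(Q)}|S(\al)|\,d\al\lesssim P^{n-Rd}Q^{-2k-2}.
\]

\textup{(ii)} If $n\ge40d2^dR(R+1)$, then the same integral is $\lesssim P^{n-Rd}Q^{-c}$ for some $c=c_{d,R}>0$.
\end{lemma}

\begin{proof}
Suppose that $|S(\al)|\le\delta_0(PL)^n$ on $\mathfrak m(Q)$, and that Proposition \ref{large} applies with $\nu<1$. Then
\[
\int_{\mathfrak m(Q)}|S(\al)|\,d\al\le(PL)^n\int_0^{\delta_0}|\mathcal A(\delta)|\,d\delta\lesssim P^{n-Rd}\delta_0^{1-\nu}.
\]
For (i), take $\ell=8$ and $w=20d2^dR(R+1)$ in Proposition \ref{large}, so that $\nu\le\frac12$. Theorem \ref{thm4} with $B=4(k+1)$ gives $\delta_0\lesssim Q^{-4k-4}$.

For (ii), take $\ell=4$ and $w=10d2^dR(R+1)$ in Proposition \ref{large}, so that $\nu<1$. Proposition \ref{point} with $\ell=1$ and $w=2R+1$ gives $\delta_0\lesssim Q^{-1/\omega}$.
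\end{proof}

\section{The singular series, the singular integral and the lower order terms}

Write $\sum^\ast_{\ba}$ for a sum over $\ba\in(\Z/q\Z)^R$ with $(a_1,\ldots,a_R,q)=1$, and put
\[
A(q)=\phi(q)^{-n}\sideset{}{^\ast}\sum_{\ba}\ \sum_{\bb\in((\Z/q\Z)^\times)^n}e\big(\ba\cdot\F(\bb)/q\big).
\]
The singular series and the singular integral are
\begin{equation}\label{singular}
\Sing=\sum_{q=1}^\infty A(q),\qquad\Int=\int_{\R^R}\int_{\mathfrak B}e\big(\be\cdot\F(\bxi)\big)\,d\bxi\,d\be .
\end{equation}

We introduce three measures on $I_j\times\Z/q\Z$, whose points we write as $(\xi_j,b_j)$. The measure $\pi_{j,q}$ gives mass $\Lambda(x)/P$ to the point $(x/P,x\bmod q)$ for each integer $x\in PI_j$. The measure $\varpi_{j,q}$ is the product of Lebesgue measure and the uniform probability measure on $(\Z/q\Z)^\times$. Their difference is $\epsilon_{j,q}=\pi_{j,q}-\varpi_{j,q}$. Put
\[
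\Delta_q=\sup|\epsilon_{j,q}(I\times\{b\})|,
\]
the supremum being over all $j$, all intervals $I\subseteq I_j$ and all residues $b$. By Chebyshev's estimate, $\Delta_q\ll1$. For $J\subseteq\{1,\ldots,n\}$ let
\[
S_J(q,\ba,\be)=\int e\big(\ba\cdot\F(\bb)/q+\be\cdot\F(\bxi)\big)\prod_{j\in J}d\epsilon_{j,q}\prod_{j\notin J}d\varpi_{j,q}.
\]
We then have the identity
\begin{equation}\label{expand}
S(\ba/q+\be P^{-d})=P^n\sum_JS_J(q,\ba,\be).
\end{equation}
The terms in Theorem \ref{thm3} are defined by
\begin{equation}\label{defEJ}
E_J(P)=\sum_{q=1}^\infty\sideset{}{^\ast}\sum_{\ba}\int_{\R^R}S_J(q,\ba,\be)\,d\be .
\end{equation}
Thus $E_\emptyset(P)=\Sing\Int$. Convergence is proved in Lemma \ref{major}. From now on we write
\[
T=q\max(1,|\be|),\qquad K_J=\frac{n-2|J|-2R}{2^{d-1}(d-1)R}.
\]

\begin{lemma}\label{local}
Suppose that $K_J>0$ and $(a_1,\ldots,a_R,q)=1$. Fix $(\xi_j,b_j)\in[0,1]\times\Z/q\Z$ for $j\in J$, and let $\mathcal C\subseteq\prod_{j\notin J}I_j$ be a box. Then, uniformly in these data,
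\[
\Psi(\mathcal C):=\int_{\bxi_{J^c}\in\mathcal C}e\big(\ba\cdot\F(\bb)/q+\be\cdot\F(\bxi)\big)\prod_{j\notin J}d\varpi_{j,q}\ll T^{-K_J+\varepsilon}.
\]
\end{lemma}

\begin{proof}
Let $Z=\lceil2T\rceil^{n+3}$. Comparing the integral with a Riemann sum in each residue class, we find that
\[
\Psi(\mathcal C)=\Big(\frac q{\phi(q)Z}\Big)^{n-|J|}\sum_{\substack{\x\in Z\mathcal C\\(x_j,q)=1}}e\big(\ba\cdot\F(\bb_J,\x)/q+\be\cdot\F(\bxi_J,\x/Z)\big)+O(T/Z).
\]
The part of the phase of degree $d$ is $\ga\cdot\F_{J^c}$, where $\ga=\ba/q+\be Z^{-d}$. We detect coprimality by
\[
1_{(x,q)=1}=\sum_{r\mid q}\frac{\mu(r)}r\sum_{c\bmod r}e(cx/r),
\]
which adds only linear terms to the phase. Hence
\[
\Psi(\mathcal C)\ll q^\varepsilon M(\ga\cdot\F_{J^c};Z)+T/Z .
\]

We claim that $\max(q',Z^d\|q'\ga\|)\ge T$ for every $q'\in\N$. If this failed, then $\|q'\ba/q\|<2T^2Z^{-d}<1/q$, and so $q\mid q'$. But then $Z^d\|q'\ga\|=q'|\be|$, and the maximum is at least $T$ after all.

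By Lemma \ref{geom}, $\codim V^\ast_{\F_{J^c}}\ge n-2|J|-2R$. The claim and Proposition \ref{simul}(ii), with $s=1$, now give $M(\ga\cdot\F_{J^c};Z)\ll T^{-K_J+\varepsilon}$.
\end{proof}

\begin{lemma}\label{SJ}
For every $J$ we have $S_J(q,\ba,\be)\ll(T\Delta_q)^{|J|}$. If $K_J>0$ and $(a_1,\ldots,a_R,q)=1$, then
\[
S_J(q,\ba,\be)\ll(T\Delta_q)^{|J|}T^{-K_J+\varepsilon}.
\]
\end{lemma}

\begin{proof}
Regard $\Psi=\Psi(\prod_{j\notin J}I_j)$ as a function of $(\xi_j,b_j)_{j\in J}$. Then $S_J=\int\Psi\prod_{j\in J}d\epsilon_{j,q}$. We sum trivially over the $b_j$ and integrate by parts once in each $\xi_j$. This gives
\[
S_J\ll(q\Delta_q)^{|J|}\max_{I\subseteq J}\,\sup\Big|\Big(\prod_{j\in I}\frac\partial{\partial\xi_j}\Big)\Psi\Big|.
\]
The derivatives insert into the integrand of $\Psi$ a polynomial in $\bxi$ of bounded degree, with coefficients $O(\max(1,|\be|)^{|J|})$. The first bound follows. For the second, write $\xi_j^m=\int_0^1mt^{m-1}1_{t<\xi_j}\,dt$ for $j\notin J$ and $m\ge1$. This reduces each monomial to integrals $\Psi(\mathcal C)$, to which Lemma \ref{local} applies.
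\end{proof}

\begin{lemma}\label{major}
Let $k\ge0$ and $n\ge d2^dR(R+2k+3)$. Then \eqref{defEJ} converges absolutely for $|J|\le k$. Suppose further that $1\le Q\le P^{1/4}$, and that $\Delta_q\ll Q^{-2}$ for all $q\le Q$. Then $E_J(P)\ll Q^{-2|J|}$ for $|J|\le k$, and
\[
\int_{\mathfrak M(Q)}S(\al)\,d\al=P^{n-Rd}\Big(\sum_{|J|\le k}E_J(P)+O(Q^{-2k-2})\Big).
\]
\end{lemma}

\begin{proof}
Give the triples $(q,\ba,\be)$ the measure used in \eqref{defEJ}. For $Y\ge1$, those with $T\le Y$ have total mass $O(Y^{R+1})$. The map $(q,\ba,\be)\mapsto\ba/q+\be P^{-d}$ is a bijection from the triples with $T\le Q$ onto $\mathfrak M(Q)$. By \eqref{expand}, we must therefore integrate $\sum_JS_J$ over $T\le Q$.

Put $j_0=R+2k+3$. If $|J|\ge j_0$, the first bound of Lemma \ref{SJ} shows that $S_J$ contributes $O(Q^{R+1-j_0})=O(Q^{-2k-2})$.

Suppose that $|J|<j_0$. Then $n-2|J|-2R\ge(d-1)2^dRj_0$, so $K_J\ge2j_0$ and
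\[
S_J\ll\Delta_q^{|J|}T^{-j_0}.
\]
By dyadic decomposition, the range $T\le Q$ contributes $O(Q^{-2|J|})$, which is acceptable if $|J|>k$. Since $\Delta_q\ll1$, the range $T>Y$ contributes $O(Y^{-2k-2})$ for any $Y\ge1$. This proves the convergence, and allows us to complete the terms with $|J|\le k$.
\end{proof}

To describe the terms with $|J|=1$, put
\begin{equation}\label{defW}
\mathfrak I_j(\xi_j)=\int_{\R^R}\int_{\prod_{i\ne j}I_i}e\big(\be\cdot\F(\bxi)\big)\prod_{i\ne j}d\xi_i\,d\be,\qquad\mathfrak W=\sum_{j=1}^n1_{I_j}\mathfrak I_j .
\end{equation}

\begin{lemma}\label{firstorder}
Suppose that $n\ge d2^dR(R+5)$. Then each $\mathfrak I_j$ is $C^1$ on $[0,1]$, we have $\int_0^1\mathfrak W=n\Int$, and \eqref{first} holds.
\end{lemma}

\begin{proof}
Here $K_{\{j\}}\ge2R+10$. The bounds for $\Psi$ and its derivative, taken with $q=1$, show that $\mathfrak I_j$ is $C^1$. Fubini's theorem gives $\int_{I_j}\mathfrak I_j=\Int$.

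Define $A_j(q;b)$ like $A(q)$, but with $b_j=b$ fixed and with the factor $\phi(q)^{1-n}$. Then
\[
E_{\{j\}}(P)=\sum_{q=1}^\infty\int A_j(q;b)\,\mathfrak I_j(\xi)\,d\epsilon_{j,q}(\xi,b).
\]
Lemma \ref{local} with $\be=\mathbf 0$ gives $A_j(q;b)\ll q^{-2}$. For a unit $u$, the substitution $(\bb,\ba)\mapsto(u\bb,u^{-d}\ba)$ preserves $\ba\cdot\F(\bb)$. Hence $A_j(q;b)=A(q)$ whenever $(b,q)=1$.

On the other residue classes, $\epsilon_{j,q}$ has total mass $O(P^{-1}\log2q)$, because each prime has $O(1)$ powers in $PI_j$. Also, the image of $\epsilon_{j,q}$ under $(\xi,b)\mapsto\xi$ is $\epsilon_{j,1}$. Therefore
\[
E_{\{j\}}(P)=\Sing\int\mathfrak I_j\,d\epsilon_{j,1}+O(P^{-1}),
\]
and summing over $j$ gives \eqref{first}.
\end{proof}

\section{Proofs of the theorems}

The explicit formula for $\psi(x,\chi)$ gives
\[
\psi(x;q,b)=1_{(b,q)=1}\frac x{\phi(q)}+O(P^\Theta L^2)\qquad(x,q\le P);
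\]
see \cite[Chapters 19--20]{Dav}. Hence $\Delta_q\ll Q^{-2}$ for all $q\le Q$, where
\[
Q=P^{(1-\Theta)/2}L^{-1}.
\]
By \eqref{QRH} we have $P^{1/17}\le Q\le P^{1/4}$. We keep this value of $Q$. By orthogonality, $N_\F(P)$ is the sum of the integrals of $S(\al)$ over $\mathfrak M(Q)$ and $\mathfrak m(Q)$.

\begin{proof}[Proof of Theorems \ref{thm3} and \ref{thm1}]
Theorem \ref{thm3} follows from Lemmas \ref{minor}(i), \ref{major} and \ref{firstorder}. Its case $k=1$ gives
\[
\mathcal R(P)\ll P^{\Theta-1}L^2+P^{2\Theta-2+\varepsilon},
\]
and the first term dominates for small $\varepsilon$. This is Theorem \ref{thm1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5}]
We combine Lemma \ref{minor}(ii) with the case $k=0$ of Lemma \ref{major}. Restricting $\Lambda$ to the primes changes $S(\al)$ by $O(P^{n-1/2})$ and $\Delta_q$ by $O(P^{-1/2})$, and Proposition \ref{large} remains valid. So the same proof applies.
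\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put
\[
c(s)=\int_0^1\mathfrak W(\xi)\xi^{s-1}\,d\xi,\qquad\mathcal D(P)=\frac1P\sum_x\Lambda(x)\,\mathfrak W\Big(\frac xP\Big)-c(1).
\]
By Theorem \ref{thm3} with $k=1$,
\begin{equation}\label{twoterm}
\mathcal R(P)=\Sing\,\mathcal D(P)+O(P^{2\Theta-2+\varepsilon}).
\end{equation}
Since $\mathfrak W$ has compact support in $(0,1)$, the function $c(s)$ is entire of exponential type. For $\Re s>1$ we have
\begin{equation}\label{mellin}
\int_1^\infty\mathcal D(P)P^{-s}\,dP=-\frac{\zeta'(s)}{\zeta(s)}\,c(s)-\frac{c(1)}{s-1}.
\end{equation}

We first prove (ii). If $\Theta<\frac34$ and $\mathcal R(P)=o(P^{-1/2})$, then $\mathcal D(P)=o(P^{-1/2})$ by \eqref{twoterm}. The left side of \eqref{mellin} is then holomorphic for $\Re s>\frac12$, and it is $o(1/(\Re s-\frac12))$ as $\Re s\to\frac12$. Hence $c(\rho)=0$ at every zero $\rho$ of $\zeta$ on the critical line. By Selberg's theorem \cite{Sel} there are $\gg Y\log Y$ distinct such zeros with $|\rho|\le Y$. But $c(1)=n\Int\ne0$, so Jensen's formula shows that $c$ has only $O(Y)$ zeros there. This is a contradiction.

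We turn to (i). If $\zeta(s)\ne0$ for $\Re s>\theta$, then $\psi(x)=x+O(x^{\theta+\varepsilon})$. Partial summation gives $\mathcal D(P)\ll P^{\theta-1+\varepsilon}$, and \eqref{twoterm} gives the same bound for $\mathcal R(P)$.

Conversely, suppose that this bound for $\mathcal R(P)$ holds for all boxes, and that $\zeta(\rho)=0$ with $\Re\rho>\theta$. Then $\rho$ is not real. By \eqref{twoterm} and \eqref{mellin}, $c(\rho)=0$ for every box. The singular integral of a box is its mass for the Leray measure $\varsigma$, which has a smooth positive density on the manifold $V(\R)\setminus\{\mathbf 0\}$; see \cite[Section 6]{Birch}. Applying this to sub-boxes of $\mathfrak B$, we see that $1_{I_j}\mathfrak I_j$ is the density of the $j$-th marginal of $\varsigma|_{\mathfrak B}$. Thus
\[
c(\rho)=\int_{\mathfrak B}\big(\xi_1^{\rho-1}+\cdots+\xi_n^{\rho-1}\big)\,d\varsigma .
\]
It follows that $\sum_j\xi_j^{\rho-1}$ vanishes on the non-empty set $V(\R)\cap(0,1)^n$. It therefore vanishes on a complex neighbourhood of a point of $V^\circ=V(\C)\cap(\C^\times)^n$.

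The projective variety defined by $\F$ is a smooth complete intersection of positive dimension. It is therefore irreducible, and it lies in no hyperplane because $d\ge2$. So $V^\circ$ is connected, and for each $j\ne1$ the rational function $\xi_1/\xi_j$ vanishes along some prime divisor. Let $(k_1,\ldots,k_n)$ denote the winding numbers of the coordinates along a loop in $V^\circ$. A small loop around that divisor has $k_1\ne k_j$. The vectors of winding numbers form a subgroup of $\Z^n$, so a single loop has $k_1\ne k_j$ for all $j\ne1$. Analytic continuation $m$ times around this loop gives
\[
\sum_{j=1}^ne(k_j\rho)^m\,\xi_j^{\rho-1}=0\qquad(m\ge0).
\]
As $\rho$ is not real, $e(k_1\rho)$ differs from every other $e(k_j\rho)$. This forces $\xi_1^{\rho-1}=0$, which is impossible. The proof is complete.
\end{proof}

\end{document}
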